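\documentclass[oneside,a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
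\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\res}{res}

\title[Tate-Shafarevich groups in one-parameter families]{Elements of given order in Tate-Shafarevich groups of one-parameter families of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We look for elements of a given order $n$ in the Tate-Shafarevich groups of the fibers of an elliptic surface over the projective line. For every surface of positive geometric genus we prove that, over a suitable number field, a positive proportion of the fibers have such elements. For every non-constant family, and over every sufficiently large number field, we find a full arithmetic progression of such fibers. The argument uses neither isogenies nor bounds for Mordell-Weil ranks, and it extends to Jacobians of any dimension. We specialize Brauer classes, and we show that their vanishing is obstructed by an Artin symbol or a power residue symbol attached to the denominator of the parameter.
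\end{abstract}

\maketitle

\section{Introduction}

\noindent
Fix a number field $K$ and polynomials $a_4,a_6\in K[t]$ with $\Delta=4a_4^3+27a_6^2\neq0$. They define a family of elliptic curves
\begin{equation}\label{eq:family}
E_t:\quad y^2=x^3+a_4(t)x+a_6(t).
\end{equation}
Given $n\geq2$, does the Tate-Shafarevich group of $E_t$ have an element of order $n$ for a positive proportion of the parameters $t$? For the family of all elliptic curves this is predicted by the heuristics of \cite{Delaunay} and \cite{BKLPR}. Over $\Q$ it is not even known that every prime is the order of such an element for a single curve, cf. \cite{SW}. We therefore allow one finite extension $L/K$, chosen in advance, and let $t$ run through the whole of $L$. Individual curves with large Tate-Shafarevich groups over varying fields were constructed in \cite{Kloosterman} and \cite{ClarkSharif}.

The best studied special case of (\ref{eq:family}) is the family of quadratic twists of a fixed curve
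\begin{equation}\label{eq:twists}
y^2=x^3+at^2x+bt^3,
\end{equation}
for which a positive answer is conjectured by Bhargava, Klagsbrun, Lemke Oliver and Shnidman \cite[Conjecture 1.1]{BKLS}. Powers of $2$ were treated by Smith \cite{Smith} for many curves over $\Q$. For odd primes $p$, the papers \cite{BKLS} and \cite{SW} prove cases of the conjecture by playing the Selmer group of a $p$-isogeny against an upper bound for the rank. Small values of $n$ can also be approached through the geometry of numbers \cite{Bhargava}. For a prime $p>5$ we know of no earlier positive proportion result, over any number field, for a family of elliptic curves without a $p$-isogeny.

\medskip\noindent
Our statements involve one invariant of the family. Assume that (\ref{eq:family}) is minimal over $K[t]$, and let $d$ be the least integer with $\deg a_4\leq4d$ and $\deg a_6\leq6d$. The family is non-constant exactly when $d\geq1$. The associated elliptic surface then has geometric genus $d-1$, and it is rational for $d=1$. The fiber at infinity is smooth when $\deg\Delta=12d$, which can always be arranged by a linear fractional change of $t$. Densities of subsets of $L$ refer to the ordering by Weil height.

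\medskip\noindent
The first theorem answers the question for all elliptic surfaces with $d\geq2$.

\begin{theorem}\label{thm:proportion}
Let $d\geq2$ and $n\geq2$. There is a finite extension $L/K$ such that
\[(\Z/n\Z)^{2d-2}\subset\Sha(E_t/L)\]
for all $t$ in a subset of $L$ of positive lower density. The same holds over every extension of $L$ of degree prime to $n$.
\end{theorem}

\begin{remark}
Suppose that the generic fiber has no $p$-isogeny over $\ov K(t)$. By Hilbert's irreducibility theorem the fibers with a $p$-isogeny over $L$ have density zero. So almost all curves produced by Theorem \ref{thm:proportion} have no such isogeny.
\end{remark}

\noindent
The second theorem includes the rational elliptic surfaces, and it holds over all large number fields.

\begin{theorem}\label{thm:progression}
Let $d\geq1$, $\deg\Delta=12d$ and $n\geq2$. There is a finite extension $L_1/K$ with the following property. For every finite extension $L/L_1$ there are $t_0\in L$ and an integer $C\geq1$ such that
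\[(\Z/n\Z)^{2}\subset\Sha(E_t/L)\qquad\text{for all }t\in t_0+C\OO_L.\]
\end{theorem}

\noindent
Colliot-Th\'el\`ene and Poonen \cite{CTP}, \cite{PoonenFamily} constructed algebraic families of nonzero elements of Tate-Shafarevich groups over $\Q$. Those elements have small order. Over a suitable number field we can prescribe any finite group, inside any given family.

\begin{corollary}\label{cor:all}
Let $d\geq1$ and let $G$ be a finite abelian group. There are a finite extension $L/K$ and a non-constant $\phi\in L(u)$ such that, for every $u\in\PP^1(L)$, the fiber $E_{\phi(u)}$ is smooth and $G$ embeds in $\Sha(E_{\phi(u)}/L)$.
\end{corollary}

\noindent
Both theorems are instances of a statement about curves of any genus. By a \emph{fibered surface} we mean a smooth projective surface $X$ over $K$ with a morphism $\pi:X\to\PP^1$ that has a section $O$ and geometrically connected fibers of genus $g\geq1$. We put $p_g=h^2(X,\OO_X)$ and $q=h^1(X,\OO_X)$. The Jacobian of a smooth fiber $X_t$ is denoted by $J_t$.

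\begin{theorem}\label{thm:general}
Let $X$ be a fibered surface over $K$ and let $n\geq2$.
\begin{enumerate}
\item[(a)] There is a finite extension $L_0/K$ such that, for every finite extension $L/L_0$ of degree prime to $n$, the set of $t\in L$ with $(\Z/n\Z)^{2p_g}\subset\Sha(J_t/L)$ has positive lower density.
\item[(b)] Assume that $X_\infty$ is smooth. There is a finite extension $L_1/K$ such that every finite extension $L/L_1$ contains a progression $t_0+C\OO_L$, with $C\geq1$, on which $X_t$ is smooth and $(\Z/n\Z)^{2(g-q)}\subset\Sha(J_t/L)$.
\end{enumerate}
\end{theorem}

\noindent
A Brauer class on the total space that vanishes on one fiber is everywhere locally trivial on all fibers that are close to it at finitely many places. This goes back to the work of Artin and Grothendieck \cite{Brauer3}. The difficulty is to show that the specialized class is not zero, because we have no control over the rational points of the fiber. For this we use the product $\beta a\cup b$, where $\beta$ is a Bockstein map, which Tate \cite{Tate} used to define a pairing on the Brauer group of a surface over a finite field. Its direct image is a class of degree three on the base. We evaluate that class at an integral point by means of local trivializations, in the manner of arithmetic Chern-Simons theory \cite{CS}.

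\medskip\noindent
The new point is that the value can be computed from the denominator of $t$, and that it is not constant. In case (a) it is given by the Artin symbol of the denominator in an extension cut out by the second cohomology of $X$. The Hodge-Tate decomposition shows that this extension is large enough (Section \ref{sec:galois}). In case (b) we write $t=x/y^n$. The value is then the product of a power residue symbol $\left(\frac{x}{y}\right)$ and the linking form of a five-dimensional manifold (Section \ref{sec:cones}). The evaluation is carried out for both cases in Section \ref{sec:reciprocity}.

\section{Notation and preliminaries}

Cohomology of schemes is \'etale cohomology, and $\Br(U)=H^2(U,\mathbb{G}_m)$. We fix $\ov K\subset\C$, denote base change to $\ov K$ by a bar, and use the comparison with singular cohomology freely. The absolute Galois group of $L$ is $G_L$. For an integer $m\geq2$ that is invertible on $U$, let
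\[\beta:H^i(U,\mu_m)\to H^{i+1}(U,\mu_m)\]
be the connecting map of the sequence $1\to\mu_m\to\mu_{m^2}\to\mu_m\to1$.

If $P$ is a bilinear form on a finite abelian group $\Gamma$, we write $\Gamma_P$ for the quotient of $\Gamma$ by the left kernel of $P$. Every quotient of a finite abelian group is isomorphic to a subgroup of it. So if the kernel of a homomorphism $\Gamma\to A$ lies in the left kernel of $P$, then $\Gamma_P$ embeds in $A$.

\medskip\noindent
For a morphism $j:Z\to U$ and a bounded below complex $\mathcal F$ on $U$, the relative cohomology $H^i(U,Z;\mathcal F)$ is the cohomology of the mapping fiber of $R\Gamma(U,\mathcal F)\to R\Gamma(Z,j^*\mathcal F)$. It is functorial for commutative squares of schemes and for morphisms in the derived category. It fits into an exact sequence
\[H^{i-1}(Z,j^*\mathcal F)\xrightarrow{\ \partial\ }H^i(U,Z;\mathcal F)\to H^i(U,\mathcal F)\to H^i(Z,j^*\mathcal F).\]
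When $j$ is an open immersion, this is cohomology with supports in $U\setminus Z$.

\begin{theorem}[\cite{SGA4}, Expos\'e XVIII, \S1.1]\label{thm:trace}
Let $f:Y\to B$ be a flat projective morphism of noetherian schemes with fibers of pure dimension one, and let $m$ be invertible on $B$. There is a trace map $R^2f_*\mu_m\to\Z/m\Z$ that commutes with base change and sends the class of a line bundle to its degree on the fibers.
\end{theorem}

Since $R^if_*\mu_m=0$ for $i>2$, the trace gives a morphism $Rf_*\mu_m^{\otimes2}\to\mu_m[-2]$. We denote by
\[f_*:H^i(Y,\mu_m^{\otimes2})\to H^{i-2}(B,\mu_m)\]
the induced map. It satisfies the projection formula.

\begin{theorem}[\cite{Brauer3}, Th\'eor\`eme 3.1 and Remarque 2.5(b)]\label{thm:artin}
Let $\mathcal C$ be a regular, flat and proper relative curve over the ring of integers of a non-archimedean local field. Then $\Br(\mathcal C)=0$.
\end{theorem}

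Let $Y_0$ be a smooth projective geometrically connected curve over a number field $L$, with a rational point and with Jacobian $J$. The Hochschild-Serre spectral sequence gives $\Br(Y_0)=\Br(L)\oplus H^1(L,J)$, and likewise over each completion. By the Hasse principle for $\Br(L)$ we get
\begin{equation}\label{eq:sha}
\Sha(J/L)=\ker\Bigl(\Br(Y_0)\to\prod_v\Br(Y_0\otimes L_v)\Bigr).
\end{equation}

\medskip\noindent
Now let $L$ be totally imaginary, and let $S$ be a finite set of finite places that contains those dividing $m$. We write
\[R=\OO_{L,S},\qquad\Sigma=\coprod_{v\in S}\Spec L_v,\]
and we regard the local invariants as isomorphisms $\inv_v:H^2(L_v,\mu_m)\to\Z/m\Z$. For a finite place $v\notin S$, the boundary map identifies $H^2(L_v,\mu_m)$ with the group $H^3_v(\Spec R,\mu_m)$ of classes supported at $v$.

\begin{lemma}\label{lem:inv}
There is an isomorphism $\inv:H^3(\Spec R,\Sigma;\mu_m)\to\Z/m\Z$ with $\inv\circ\,\partial=\sum_{v\in S}\inv_v$. For a finite place $v\notin S$, its composite with the natural map from $H^3_v(\Spec R,\mu_m)$ equals $-\inv_v$.
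\end{lemma}

\begin{proof}
By \cite[II.2.1 and II.2.2]{Milne} we have $H^3(\Spec R,\mathbb{G}_m)=0$, and $\Br(R)$ is the kernel of the sum of invariants on $\bigoplus_{v\in S}\Br(L_v)$. In particular $\Br(R)$ is divisible, so $H^3(\Spec R,\mu_m)=0$. The first claim now follows from the exact sequence of the pair.

Put $U=\Spec R\setminus\{v\}$. Every element of $H^2(L_v,\mu_m)$ is the restriction of some $\xi\in H^2(U,\mu_m)$. The map of pairs $(\Spec R,\Sigma)\to(\Spec R,U)$ pulls $\partial\xi$ back to $\partial(\xi|_\Sigma)$. By reciprocity this class has invariant $\sum_{w\in S}\inv_w\xi=-\inv_v\xi$.
\end{proof}

The next two sections construct examples of the following structure.

\begin{definition}\label{def:datum}
Let $k$ be a field of characteristic zero. A \emph{pointed family} $(f,o,D)$ over $k$ consists of
\begin{enumerate}
\item[(1)] a flat projective morphism $f:Y\to B$ onto a smooth $k$-variety, which has a section and whose fibers are geometrically connected of pure dimension one,
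\item[(2)] a point $o\in B(k)$ with smooth fiber $Y_o$,
\item[(3)] a smooth divisor $i:D\to B$ that does not contain $o$.
\end{enumerate}
A \emph{residue datum of level $m$} on it consists of a finite abelian group $\Gamma$, a homomorphism $\gamma\mapsto a_\gamma$ from $\Gamma$ to $H^2(Y,\mu_m)$, and a bilinear map $\chi:\Gamma\times\Gamma\to H^1(D,\Z/m\Z)$. We require that, for all $\gamma,\delta\in\Gamma$,
\begin{equation}\label{eq:datum}
a_\gamma|_{Y_o}=0,\qquad f_*(\beta a_\gamma\cup a_\delta)=i_*\chi(\gamma,\delta)\quad\text{in }H^3(B,\mu_m).
\end{equation}
Here $i_*$ is the Gysin map.
\end{definition}

\section{Fibered surfaces and Galois action}\label{sec:galois}

In this section $X$ is a fibered surface whose fiber $X_0$ is smooth. We construct a residue datum on the pointed family $(\pi,0,\{\infty\})$ from the Galois action on the second cohomology.

\begin{lemma}\label{lem:h1}
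Let $F$ be a smooth fiber of $X(\C)$. Then $H_i(X(\C),F;\Z)=0$ for $i\leq1$. Hence $H^i(X(\C),F;A)=0$ for $i\leq1$ and every abelian group $A$, and $H^2(X(\C),F;\Z)$ is torsion-free.
\end{lemma}

\begin{proof}
The union of the smooth fibers is a fiber bundle with a section. Its fundamental group is therefore generated by loops in $F$ and loops in $O$, and it maps onto $\pi_1(X(\C))$. As $O$ is simply connected, $\pi_1(F)$ maps onto $\pi_1(X(\C))$. This proves the first claim. The others follow from the universal coefficient theorem.
\end{proof}

We put
\[\Lambda=H^2(\ov X,\ov X_0;\widehat\Z(1))=\prod_\ell\Lambda_\ell.\]
By Lemma \ref{lem:h1} this is a free $\widehat\Z$-module of finite rank. The intersection form of $\ov X$ induces a Galois invariant symmetric form $\langle\cdot,\cdot\rangle$ on it. Let $K_m$ be the extension of $K$ cut out by $\Lambda/m\Lambda$. For $\sigma\in G_{K_m}$ we define
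\[N_\sigma=\frac{\sigma-1}{m}\in\End(\Lambda/m\Lambda).\]
The map $\sigma\mapsto N_\sigma$ is a homomorphism to the additive group, with kernel $G_{K_{m^2}}$. So $K_{m^2}/K_m$ is abelian of exponent dividing $m$.

\begin{proposition}\label{prop:artin}
Let $L$ be a finite extension of $K_m$. The pointed family $(\pi,0,\{\infty\})$ over $L$ has a residue datum of level $m$ with $\Gamma=\Lambda/m\Lambda$ and
\[\chi(\gamma,\delta)(\sigma)=\langle N_\sigma\gamma,\delta\rangle\qquad(\sigma\in G_L).\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:h1} and the Hochschild-Serre spectral sequence,
\begin{equation}\label{eq:descent}
H^2(X_L,X_{0,L};A)=H^2(\ov X,\ov X_0;A)^{G_L}
\end{equation}
for every finite $G_L$-module $A$. For $A=\mu_m$ the right side contains $\Gamma$. Let $a_\gamma$ be the image of $\gamma$ in $H^2(X_L,\mu_m)$. It vanishes on $X_{0,L}$.

Next take $A=\Hom(\Lambda/m^2\Lambda,\mu_{m^2})$. By (\ref{eq:descent}) the inclusion of $\Lambda/m^2\Lambda$ in $H^2(\ov X,\ov X_0;\mu_{m^2})$ defines a class $\omega\in H^2(X_L,X_{0,L};A)$. Evaluation on $A$ pairs the exact sequence
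\[0\to\Lambda/m\Lambda\xrightarrow{\ m\ }\Lambda/m^2\Lambda\to\Lambda/m\Lambda\to0\]
into the sequence $1\to\mu_m\to\mu_{m^2}\to\mu_m\to1$, with the same pairing on the two outer terms. Regard $\gamma$ as an element of $H^0(L,\Lambda/m\Lambda)$. Then $\gamma\cup\omega$ has image $a_\gamma$, as one checks over $\ov K$ using (\ref{eq:descent}).

The connecting map of the first sequence sends $\gamma$ to the homomorphism $\sigma\mapsto N_\sigma\gamma$. Choose a basis $(e_j)$ of $\Gamma$ and write $N_\sigma\gamma=\sum_j\psi_j(\sigma)e_j$, where $\psi_j\in H^1(L,\Z/m\Z)$. Cup product with $\omega$ commutes with the connecting maps, so
\begin{equation}\label{eq:bockstein}
\beta a_\gamma=\sum_j\psi_j\cup a_{e_j}.
\end{equation}

Let $h\in H^2(\PP^1_L,\mu_m)$ be the class of the point $\infty$. The class $\pi_*(a_{e_j}\cup a_\delta)$ lies in
\[H^2(\PP^1_L,\mu_m)=H^2(L,\mu_m)\oplus(\Z/m\Z)h.\]
Its first component is its restriction to the point $0$. This vanishes because the trace commutes with base change. The second component can be computed over $\ov K$, where $\pi_*$ sends the class $[O]\cup\pi^*h$ of a point to $h$. Hence $\pi_*(a_{e_j}\cup a_\delta)=\langle e_j,\delta\rangle h$. By (\ref{eq:bockstein}) and the projection formula,
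\[\pi_*(\beta a_\gamma\cup a_\delta)=\sum_j\langle e_j,\delta\rangle\,\psi_j\cup h=i_*\chi(\gamma,\delta).\qedhere\]
\end{proof}

To see that these characters are far from trivial we use the following two results of $\ell$-adic Hodge theory.

\begin{theorem}[\cite{Faltings}; \cite{Sen}, Theorem 1]\label{thm:sen}
Let $v$ be a place of $K$ above $\ell$.
\begin{enumerate}
\item[(1)] The representation $H^2(\ov X,\Q_\ell(1))$ of $G_{K_v}$ is Hodge-Tate, with weights in $\{-1,0,1\}$. The weights $1$ and $-1$ both have multiplicity $p_g$.
\item[(2)] Let $H$ be a Hodge-Tate representation of $G_{K_v}$, and let $\Theta$ be the operator on $H\otimes\C_\ell$ that acts as multiplication by $k$ in weight $k$. Then $\Theta$ lies in the $\C_\ell$-span of the Lie algebra of the image of $G_{K_v}$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:sigma}
For every $n\geq2$ there are a power $m$ of $n$ and an element $\sigma\in G_K$ fixing $K_m(\sqrt{-1})$ with the following property. If $P$ is the form $\langle N_\sigma\cdot,\cdot\rangle$ on $\Gamma=\Lambda/m\Lambda$, then $\Gamma_P$ contains $(\Z/n\Z)^{2p_g}$.
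\end{lemma}

\begin{proof}
Put $K'=K_{2n}(\sqrt{-1})$. For $\ell\mid n$ the image $G_\ell$ of $G_{K'}$ in $\mathrm{GL}(\Lambda_\ell)$ is a pro-$\ell$ group. Hence the image of $G_{K'}$ in $\prod_{\ell\mid n}\mathrm{GL}(\Lambda_\ell)$ is the full product $\prod_{\ell\mid n}G_\ell$.

The classes of $O$ and $X_0$ span a nondegenerate plane in $H^2(\ov X,\Q_\ell(1))$, on which $G_K$ acts trivially. Let $H_\ell$ be its orthogonal complement. The image of $\Lambda_\ell\otimes\Q_\ell$ in $H^2(\ov X,\Q_\ell(1))$ is $[X_0]^\perp=\Q_\ell[X_0]\oplus H_\ell$. So for $N$ in the Lie algebra $\mathfrak g_\ell$ of $G_\ell$, the rank of the form $\langle N\cdot,\cdot\rangle$ is the rank of the operator induced by $N$ on $H_\ell$.

By Theorem \ref{thm:sen}, some element of $\mathfrak g_\ell\otimes\C_\ell$ has rank $2p_g$ on $H_\ell\otimes\C_\ell$. Having rank at least $2p_g$ is a Zariski open condition, so it holds for some $N_\ell\in\mathfrak g_\ell$. After multiplying $N_\ell$ by a power of $\ell$, we may assume that $N_\ell\in\ell^2\End(\Lambda_\ell)$ and $\exp N_\ell\in G_\ell$. Choose $\sigma_0\in G_{K'}$ that acts on $\Lambda_\ell$ as $\exp N_\ell$ for all $\ell\mid n$.

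Let $m$ be a power of $n$ and put $\sigma=\sigma_0^m$. The operators $N_\ell^k/k!$ are integral, so $\sigma\equiv1+mN_\ell\pmod{m^2}$ on $\Lambda_\ell$. Thus $\sigma$ fixes $K_m$, and the $\ell$-part of $N_\sigma$ is $N_\ell$ modulo $m$. The matrix of $\langle N_\ell\cdot,\cdot\rangle$ has at least $2p_g$ nonzero elementary divisors, and they do not depend on $m$. It suffices to take $m$ so large that $m/n$ is divisible by all of them.
\end{proof}

\section{Cones over fibered surfaces}\label{sec:cones}

When $p_g=0$, Lemma \ref{lem:sigma} gives nothing. We then use classes that are ramified along the fiber at infinity, and we remove their ramification by a change of base. Assume that $X_0$ and $X_\infty$ are smooth. Fix $n\geq2$ and consider the morphism
\[B=\mathbb A^2\setminus\{(0,0)\}\to\PP^1,\qquad(x,y)\mapsto t=x/y^n.\]
We put
\[Y=X\times_{\PP^1}B,\qquad o=(0,1),\qquad D=\{y=0\}\cong\mathbb G_m.\]
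With the projection $f:Y\to B$ this is a pointed family.

The open set $y\neq0$ of $Y$ is isomorphic to $(X\setminus X_\infty)\times\mathbb G_m$, and $f$ is smooth near $f^{-1}(D)$. So $Y$ is smooth. The positive real numbers $r$ act on $Y(\C)$ through $(x,y)\mapsto(r^nx,ry)$. This action identifies $Y(\C)$ with $M\times\mathbb R$, where $M$ is the preimage of the unit sphere. Thus $M$ is a closed, connected and oriented manifold of dimension five. It is a Seifert bundle over $X(\C)$, and the next lemma is a variant of a computation of Koll\'ar \cite{Kollar}.

\begin{lemma}\label{lem:torsion}
The torsion subgroup $\mathcal T$ of $H^3(M,\Z)$ contains $(\Z/n\Z)^{2(g-q)}$.
\end{lemma}

\begin{proof}
In this proof varieties are regarded as complex manifolds, and coefficients are in $\Z$. Put $F=X_\infty$, $X^\circ=X\setminus F$ and $Z=f^{-1}(D)=F\times\C^*$. Then $Y\setminus Z=X^\circ\times\C^*$. We use the Gysin sequence
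\[H^2(X^\circ\times\C^*)\xrightarrow{\ \res\ }H^1(Z)\to H^3(Y).\]
Let $\eta$ be the generator of $H^1(\C^*)$ given by the coordinate $y$. The first group is $H^2(X^\circ)\oplus(H^1(X^\circ)\cup\eta)$. Since $F\cdot O=1$, the Gysin map $H^0(F)\to H^2(X)$ is injective, so $H^1(X^\circ)=H^1(X)$.

Let $I\subset H^1(F)$ be the image of $H^1(X)$. It has rank $2q$ by Lemma \ref{lem:h1}. Let $I'$ be the kernel of the Gysin map $H^1(F)\to H^3(X)$, which is the group of residues of classes in $H^2(X^\circ)$. The divisor $F$ pulls back to $nZ$ on $Y$. Hence $\res$ maps $H^2(X^\circ)$ onto $nI'\subset H^1(F)\subset H^1(Z)$. It maps $H^1(X)\cup\eta$ onto $I$. It follows that the group
\[Q=H^1(F)/(nI'+I)\]
embeds in $H^3(Y)=H^3(M)$.

By Poincar\'e duality $I'\otimes\Q$ is the orthogonal complement of $I\otimes\Q$. The latter is a Hodge substructure of the polarized Hodge structure $H^1(F,\Q)$, so the cup product is nondegenerate on it. Therefore $I+I'$ has finite index in $H^1(F)$, and $Q$ is finite. Finally, $Q$ maps onto $H^1(F)/(nH^1(F)+I)$, which maps onto $(\Z/n\Z)^{2(g-q)}$.
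\end{proof}

Let $m$ be a multiple of $n$ that kills $\mathcal T$. Fix a primitive $m^2$-th root of unity in $\ov K$. It identifies $\mu_{m^2}$ with $\Z/m^2\Z$, and its $m$-th power identifies $\mu_m$ with $\Z/m\Z$. Over any field containing $\mu_m$, let $\kappa\in H^1(D,\Z/m\Z)$ be the Kummer class of the unit $x$.

\begin{proposition}\label{prop:kubota}
There is a totally imaginary finite extension $L_1$ of $K(\mu_m)$ over which $(f,o,D)$ has a residue datum of level $m$ with
\[\chi(\gamma,\delta)=P(\gamma,\delta)\,\kappa,\]
where $P:\Gamma\times\Gamma\to\Z/m\Z$ is a bilinear form with $\Gamma_P\cong\mathcal T$.
\end{proposition}

\begin{proof}
A residue datum involves finitely many classes and finitely many relations, and \'etale cohomology commutes with the limit over finite extensions of $K$. It is therefore enough to construct one over $\ov K$.

Let $\Gamma$ be the kernel of $H^2(\ov Y,\mu_m)\to H^2(\ov Y_o,\mu_m)$, and let $a_\gamma=\gamma$. Let $[O]$ denote the class of the section of $f$. Then
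\begin{equation}\label{eq:splitting}
H^2(\ov Y,\mu_m)=\Gamma\oplus(\Z/m\Z)[O].
\end{equation}
The space $B(\C)$ has the homotopy type of $S^3$, and the complement of $D$ has that of $S^1$. So $H^3(\ov B,\mu_m)$ is cyclic of order $m$, generated by $i_*\kappa$. We define $P$ by
\[f_*(\beta\gamma\cup\delta)=P(\gamma,\delta)\,i_*\kappa.\]
Then (\ref{eq:datum}) holds, and it remains to determine $\Gamma_P$.

The group $H^5(\ov Y,\mu_m^{\otimes2})=H^5(M,\Z/m\Z)$ is also cyclic of order $m$. On it the map $f_*$ is surjective, because $f_*([O]\cup f^*w)=w$ for $w\in H^3(\ov B,\mu_m)$. Hence it is bijective.

The image of $\beta:H^2(M,\Z/m\Z)\to H^3(M,\Z/m\Z)$ is the reduction modulo $m$ of $H^3(M,\Z)[m]=\mathcal T$. This image is isomorphic to $\mathcal T$, since $\mathcal T$ is a direct summand of $H^3(M,\Z)$ killed by $m$. The class $[O]$ is integral, so $\beta[O]=0$ and $\beta(\Gamma)\cong\mathcal T$. Moreover $\beta\gamma\cup[O]=0$ for all $\gamma$, because this is the reduction of a torsion element of $H^5(M,\Z)=\Z$. By (\ref{eq:splitting}) and Poincar\'e duality on $M$, the left kernel of $P$ is the kernel of $\beta$ on $\Gamma$. So $\Gamma_P\cong\beta(\Gamma)\cong\mathcal T$.
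\end{proof}

\section{Computing obstructions by reciprocity}\label{sec:reciprocity}

Let $(f,o,D)$ be a pointed family over a totally imaginary number field $L$, with a residue datum of level $m$. Fix models $\mathcal D\subset\mathcal B$ of $D\subset B$ over some localization of $\OO_L$. For every sufficiently large finite set $S$ of finite places, the following conditions hold over $R=\OO_{L,S}$.
\begin{enumerate}
\item[(1)] The integer $m$ is invertible, $\mathcal B$ is smooth and separated, $\mathcal D$ is a smooth relative divisor, and $o$ extends to a section disjoint from $\mathcal D$.
\item[(2)] The morphism $f$ extends to a flat projective morphism $\mathcal Y\to\mathcal B$ with fibers of pure dimension one.
\item[(3)] The classes $a_\gamma$ and $\chi(\gamma,\delta)$ extend to $\mathcal Y$ and $\mathcal D$, and the second identity in (\ref{eq:datum}) holds on $\mathcal B$.
\end{enumerate}
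We fix such a set $S$ and keep the same notation for the extended objects.

Let $z\in\mathcal B(R)$ be a point that does not lie in $D(L)$. For a finite place $v\notin S$, let $z(v)$ be its reduction and let $(z\cdot\mathcal D)_v$ be its intersection multiplicity with $\mathcal D$. We define a bilinear form on $\Gamma$ by the finite sum
\begin{equation}\label{eq:form}
P_z(\gamma,\delta)=\sum_{v\notin S,\ z(v)\in\mathcal D}(z\cdot\mathcal D)_v\;\chi(\gamma,\delta)(\Frob_{z(v)})\in\Z/m\Z.
\end{equation}

\begin{proposition}\label{prop:key}
There is a neighborhood $W$ of $o$ in $\prod_{v\in S}B(L_v)$ with the following property. If $z\in\mathcal B(R)$ lies in $W$, then $z\notin D(L)$, the fiber $Y_z$ is smooth, and $\Gamma_{P_z}$ embeds in the Tate-Shafarevich group over $L$ of the Jacobian of $Y_z$.
\end{proposition}

\begin{proof}
\emph{Step 1: the neighborhood.} The classes $a_\gamma$ vanish on $Y_o$. By proper base change they vanish over the henselization of $B$ at $o$. So there are an \'etale morphism $V\to B$ and a point $\tilde o\in V(L)$ above $o$ such that all $a_\gamma$ vanish on $Y\times_BV$. We shrink $V$ so that its image avoids $D$ and the points with singular fibers.

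For $v\in S$, the implicit function theorem gives a neighborhood $W_v$ of $o$ in $B(L_v)$ and a continuous lifting $z\mapsto\tilde z_v\in V(L_v)$ on it that sends $o$ to $\tilde o$. We put $W=\prod_{v\in S}W_v$. This neighborhood will be shrunk once more in Step 4.

\medskip\noindent
\emph{Step 2: local triviality.} Let $z\in\mathcal B(R)\cap W$, and let $\alpha_z(\gamma)\in\Br(Y_z)$ be the image of $a_\gamma$. The scheme $\mathcal Y_z=\mathcal Y\times_{\mathcal B,z}\Spec R$ is flat over $R$ with smooth connected generic fiber, so it is integral. By \cite{Lipman} there is a projective morphism $\mathcal C\to\mathcal Y_z$ from a regular scheme that is an isomorphism on generic fibers.

For $v\in S$, the class $\alpha_z(\gamma)$ vanishes over $L_v$ because $z$ lifts to $V(L_v)$. For the other finite places it vanishes by Theorem \ref{thm:artin}, because it extends to $\mathcal C$. At the complex places it vanishes by Tsen's theorem. By (\ref{eq:sha}), $\alpha_z$ is a homomorphism from $\Gamma$ to the Tate-Shafarevich group. It remains to prove that, after shrinking $W$,
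\begin{equation}\label{eq:goal}
\alpha_z(\gamma)=0\quad\Longrightarrow\quad P_z(\gamma,\delta)=0\ \text{ for all }\delta\in\Gamma.
\end{equation}
As $\Gamma$ is finite, we may fix $\gamma$ and $\delta$.

\medskip\noindent
\emph{Step 3: an invariant that vanishes with $\alpha_z(\gamma)$.} Put $\mathcal K=Rf_*\mu_m$, a complex on $\mathcal B$. Cup product with $\beta a_\gamma$, followed by the trace, is a morphism
\[\theta:\mathcal K\to Rf_*\mu_m^{\otimes2}[3]\to\mu_m[1].\]
The class $a_\delta\in H^2(\mathcal B,\mathcal K)$ vanishes on $V$. Choose a lift $\tilde a\in H^2(\mathcal B,V;\mathcal K)$. Then $\theta(\tilde a)\in H^3(\mathcal B,V;\mu_m)$ is a lift of $f_*(\beta a_\gamma\cup a_\delta)$. The point $z$ and the points $\tilde z_v$ define a map of pairs $(\Spec R,\Sigma)\to(\mathcal B,V)$. With Lemma \ref{lem:inv} we put
\[I(z)=\inv\bigl(z^*\theta(\tilde a)\bigr)=\inv\bigl((z^*\theta)(z^*\tilde a)\bigr)\in\Z/m\Z.\]
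We claim that
\begin{equation}\label{eq:vanishing}
\alpha_z(\gamma)=0\quad\Longrightarrow\quad I(z)=0.
\end{equation}

Let $f_z$ and $\rho$ be the structure morphisms of $\mathcal Y_z$ and $\mathcal C$. By proper base change and Theorem \ref{thm:trace}, $z^*\theta$ is cup product with $\beta a_\gamma|_{\mathcal Y_z}$ followed by the trace of $f_z$. The trace of $f_z$ is the composite of the pullback $R^2f_{z*}\mu_m\to R^2\rho_*\mu_m$ and the trace of $\rho$. Indeed, the two maps agree at the generic point of $\Spec R$, and a map to a constant sheaf is determined there. Therefore $z^*\theta$ factors as
\[Rf_{z*}\mu_m\to R\rho_*\mu_m\xrightarrow{\ \beta a_\gamma|_{\mathcal C}\ }R\rho_*\mu_m^{\otimes2}[3]\to\mu_m[1].\]

Suppose that $\alpha_z(\gamma)=0$. Since $\mathcal C$ is regular and integral, $\Br(\mathcal C)$ injects into $\Br(Y_z)$. By the Kummer sequence, $a_\gamma|_{\mathcal C}$ is the class of a line bundle. It then lifts to $H^2(\mathcal C,\mu_{m^2})$, so $\beta a_\gamma|_{\mathcal C}=0$. Hence $z^*\theta=0$, which proves (\ref{eq:vanishing}).

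\medskip\noindent
\emph{Step 4: the value of the invariant.} Write $\chi=\chi(\gamma,\delta)$. By purity for the smooth pair $(\mathcal B,\mathcal D)$, the class $\chi$ corresponds to a class
\[c\in H^3(\mathcal B,\mathcal B\setminus\mathcal D;\mu_m)\]
that lifts $i_*\chi$. Since $V$ maps to $\mathcal B\setminus\mathcal D$, the class $c$ has an image $c'$ in $H^3(\mathcal B,V;\mu_m)$. By (\ref{eq:datum}), $c'$ and $\theta(\tilde a)$ lift the same class. So
\[\theta(\tilde a)=c'+\partial\xi\]
for some $\xi\in H^2(V,\mu_m)$. Lemma \ref{lem:inv} gives
\[I(z)=\inv(z^*c')+\sum_{v\in S}\inv_v\xi(\tilde z_v).\]
The evaluation of a Brauer class on $V(L_v)$ is locally constant \cite[Proposition 8.2.9]{PoonenBook}. We shrink $W$ so that the last sum is a constant $I_0$.

The class $z^*c'$ is the image of $z^*c$, which is supported at the finitely many places $v\notin S$ with $z(v)\in\mathcal D$. Fix such a place, and pass to the henselization of $\mathcal B$ at $z(v)$. There $\mathcal D$ has an equation $s=0$, and $\chi$ is the restriction of the unramified character $\chi_v$ that takes the value $\chi(\Frob_{z(v)})$ on Frobenius. Up to a universal sign, $c$ is the boundary of $\chi_v\cup(s)$, where $(s)$ is the Kummer class of $s$. So, up to the same sign, the component of $z^*c$ at $v$ corresponds to the cyclic algebra $(\chi_v,s(z))$ over $L_v$. The invariant of this algebra is
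\[v(s(z))\,\chi(\Frob_{z(v)})=(z\cdot\mathcal D)_v\,\chi(\Frob_{z(v)}).\]
By the second part of Lemma \ref{lem:inv} we obtain
\[I(z)=\pm P_z(\gamma,\delta)+I_0.\]

Now take $z=o$. We have $\alpha_o(\gamma)=0$ by (\ref{eq:datum}), so $I(o)=0$ by (\ref{eq:vanishing}). Also $P_o=0$, since $o$ does not meet $\mathcal D$. Hence $I_0=0$, and (\ref{eq:goal}) follows from (\ref{eq:vanishing}).
\end{proof}

\begin{remark}
One expects $P_z(\gamma,\delta)$ to be, up to sign, the Cassels-Tate pairing of $\alpha_z(\gamma)$ and $\alpha_z(\delta)$. We neither prove nor use this.
\end{remark}

\section{Proofs of main results}

For $t\in L$ and a finite set $S$ of finite places, let
\[\mathfrak d(t)=\prod_{v\notin S}\mathfrak p_v^{\max(0,-v(t))}\]
be the part of the denominator of $t$ that is prime to $S$.

\begin{lemma}\label{lem:density}
Let $L$ be totally imaginary, let $L'/L$ be a finite abelian extension unramified outside $S$, and assume that $R=\OO_{L,S}$ is a principal ideal domain. Let $\tau\in\Gal(L'/L)$, and let $W$ be a neighborhood of $0$ in $\prod_{v\in S}L_v$. Then the set of $t\in L\cap W$ for which $\mathfrak d(t)$ has Artin symbol $\tau$ has positive lower density in $L$.
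\end{lemma}

\begin{proof}
Choose a prime $\mathfrak q\notin S$ with Frobenius $\tau$, and a generator $y_0\in\OO_L$ of $\mathfrak qR$. Let $\mathfrak m$ be a high power of the product of the primes in $S$. Consider the pairs
\[x\in\mathfrak m,\qquad y\in y_0+\mathfrak m,\qquad xR+yR=R.\]
For such a pair $t=x/y$ lies in $W$, and $\mathfrak d(t)$ is the part of $(y)$ prime to $S$. By Artin reciprocity it has the same symbol as $\mathfrak q$, because $y/y_0$ is close to $1$ at the places of $S$ and $L$ has no real places. Moreover the ideal $x\OO_L+y\OO_L$ is the $S$-part of $(y_0)$, so it does not depend on the pair.

Put $e=[L:\Q]$. We count the pairs with $|x|\leq T$ and $T/2\leq|y|\leq T$ in every complex embedding. Without the coprimality condition, their number is asymptotic to a positive multiple of $T^{2e}$. Those with $x,y\in\mathfrak p$ number $O(T^{2e}/\mathrm N\mathfrak p^2)$, uniformly in the prime $\mathfrak p$, because $y\neq0$. The elementary sieve then shows that the coprime pairs have limiting proportion $\prod_{\mathfrak p\notin S}(1-\mathrm N\mathfrak p^{-2})>0$.

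Two of these pairs with the same quotient differ by a unit of $\OO_L$ whose conjugates have absolute value at most $2$. There are finitely many such units. So we obtain $\gg T^{2e}$ values of $t$, all of absolute Weil height at most $T$. By Schanuel's theorem \cite{Schanuel}, $L$ has $O(T^{2e})$ elements of height at most $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(a)]
A linear fractional change of $t$ changes the height by a bounded factor, so it preserves positivity of the lower density. We may therefore assume that $X_0$ is smooth. Take $m$, $\sigma$ and $P$ from Lemma \ref{lem:sigma}, and put $L_0=K_m(\sqrt{-1})$.

Let $L/L_0$ have degree prime to $n$, and put $L'=LK_{m^2}$. The extension $L_0K_{m^2}/L_0$ is abelian of exponent dividing $m$, so it is linearly disjoint from $L$. Hence there is $\tau\in\Gal(L'/L)$ with $N_\tau=N_\sigma$.

Apply Proposition \ref{prop:key} to the residue datum of Proposition \ref{prop:artin}, with $\mathcal B=\PP^1_R$. We take $S$ so large that $L'/L$ is unramified outside $S$ and $R$ is principal. Every $t\in L$ defines a point of $\mathcal B(R)$, and $(t\cdot\mathcal D)_v=\max(0,-v(t))$. If $\tau(t)\in\Gal(L'/L)$ is the Artin symbol of $\mathfrak d(t)$, formula (\ref{eq:form}) becomes
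\[P_t(\gamma,\delta)=\langle N_{\tau(t)}\gamma,\delta\rangle.\]
So $P_t=P$ whenever $\tau(t)=\tau$. We conclude that there is an open neighborhood $W$ of $0$ in $\prod_{v\in S}L_v$ such that
\begin{equation}\label{eq:criterion}
t\in L\cap W,\ \tau(t)=\tau\quad\Longrightarrow\quad X_t\text{ is smooth and }(\Z/n\Z)^{2p_g}\subset\Sha(J_t/L).
\end{equation}
By Lemma \ref{lem:density} these parameters have positive lower density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(b)]
After a translation of $t$ we may assume that $X_0$ is smooth. Take $m$, $L_1$ and $P$ from Proposition \ref{prop:kubota}. The residue datum pulls back to every finite extension $L/L_1$. We apply Proposition \ref{prop:key} with $\mathcal B$ the complement of the zero section in $\mathbb A^2_R$. The points of $\mathcal B(R)$ are the pairs $z=(x,y)$ with $xR+yR=R$, and $Y_z=X_{x/y^n}$. Under our identification of $\mu_m$ with $\Z/m\Z$, formula (\ref{eq:form}) becomes
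\[P_z=\left(\frac{x}{y}\right)_m\cdot P,\qquad\text{where}\quad\left(\frac{x}{y}\right)_m=\sum_{v\notin S,\ v\mid y}v(y)\left(\frac{x}{\mathfrak p_v}\right)_m\]
is the $m$-th power residue symbol, written additively.

Choose a prime $\mathfrak q\notin S$. By the Chinese remainder theorem there is $y\in\OO_L$ that is close to $1$ at the places of $S$ and has valuation $1$ at $\mathfrak q$. Likewise there is $x_0\in\OO_L$ that is close to $0$ at the places of $S$, generates $(\OO_L/\mathfrak q)^*$, and is congruent to $1$ modulo the other primes dividing $y$.

Let $C$ be a positive integer that is sufficiently divisible by the primes of $S$. For every $x\in x_0+Cy^n\OO_L$, the pair $z=(x,y)$ lies in $\mathcal B(R)\cap W$, and its symbol is a unit of $\Z/m\Z$. Therefore $\Gamma_{P_z}=\Gamma_P\cong\mathcal T$. By Lemma \ref{lem:torsion} this group contains $(\Z/n\Z)^{2(g-q)}$. The corresponding parameters $t=x/y^n$ fill the progression $x_0/y^n+C\OO_L$.
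\end{proof}

\begin{remark}
The symbol in the last proof is the one used by Kubota and by Bass, Milnor and Serre \cite{BMS} to show that the congruence subgroup property fails over totally imaginary fields. It is nontrivial over every such field containing $\mu_m$. In contrast, the characters of Proposition \ref{prop:artin} become trivial over $K_{m^2}$. This accounts for the different conditions on $L$ in parts (a) and (b).
\end{remark}

\begin{proof}[Proofs of Theorems \ref{thm:proportion} and \ref{thm:progression}]
Let $X$ be the minimal elliptic surface attached to (\ref{eq:family}). For $d\geq1$ it has $g=1$, $q=0$ and $p_g=d-1$. The two statements are parts (a) and (b) of Theorem \ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Choose the coordinate $t$ so that the fibers at $0$ and $\infty$ are smooth. The substitution $t\mapsto t^k$ then replaces $d$ by $kd$. So we may assume that $G\subset(\Z/n\Z)^{2d-2}$ for some $n\geq2$. Let $L$, $m$, $S$, $W$ and $\tau$ be as in the proof of Theorem \ref{thm:general}(a), and let $t_0$ satisfy the hypotheses of (\ref{eq:criterion}).

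As in \cite{CTP}, we use a map whose image is small at finitely many places. Let $S'$ be the union of $S$ and the set of primes dividing $\mathfrak d(t_0)$. Choose $b\in L$ that is not a square in $L_v$ for any $v\in S'$, and put
\[\phi(u)=t_0+\left(\frac{\varepsilon}{u^2-b}\right)^m,\qquad\varepsilon\in L^*.\]
For $v\in S'$ the function $1/(u^2-b)$ is bounded on $\PP^1(L_v)$. We take $\varepsilon$ so small at these places that, for all $u\in\PP^1(L)$, we have $\phi(u)\in W$ and $v(\phi(u))=v(t_0)$ for $v\in S'\setminus S$.

At a finite place outside $S'$ the element $t_0$ is integral, so any negative valuation of $\phi(u)$ there is divisible by $m$. Thus $\mathfrak d(\phi(u))$ is the product of $\mathfrak d(t_0)$ and the $m$-th power of an ideal. Since $\Gal(L'/L)$ is killed by $m$, we get $\tau(\phi(u))=\tau$. The claim follows from (\ref{eq:criterion}).
\end{proof}

\begin{remark}
Two problems are left open. Our fields depend on $n$, so the question for a fixed ground field is untouched. For $d=1$, a case that includes the family (\ref{eq:twists}), the progression of Theorem \ref{thm:progression} has positive density in a fractional ideal but density zero in $L$. It would be interesting to decide whether a positive proportion of all fibers of a rational elliptic surface have an element of order $n$ in their Tate-Shafarevich group, over some number field.
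\end{remark}

\begin{thebibliography}{99}

\bibitem{SGA4}
M.~Artin, A.~Grothendieck, and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 3}, Lecture Notes in Mathematics, vol.~305, Springer-Verlag, Berlin, 1973.

\bibitem{BMS}
H.~Bass, J.~Milnor, and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem{Bhargava}
M.~Bhargava, \emph{A positive proportion of plane cubics fail the Hasse principle}, arXiv:1402.1131.

\bibitem{BKLPR}
M.~Bhargava, D.~Kane, H.~W. Lenstra, B.~Poonen, and E.~Rains, \emph{Modeling the distribution of ranks, Selmer groups, and Shafarevich-Tate groups of elliptic curves}, Camb. J. Math. \textbf{3} (2015), 275--321.

\bibitem{BKLS}
M.~Bhargava, Z.~Klagsbrun, R.~J. Lemke~Oliver, and A.~Shnidman, \emph{Elements of given order in Tate-Shafarevich groups of abelian varieties in quadratic twist families}, arXiv:1904.00116.

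\bibitem{CS}
H.-J. Chung, D.~Kim, M.~Kim, J.~Park, and H.~Yoo, \emph{Arithmetic Chern-Simons theory II}, arXiv:1609.03012.

\bibitem{ClarkSharif}
P.~L. Clark and S.~Sharif, \emph{Period, index and potential Sha}, Algebra Number Theory \textbf{4} (2010), 151--174.

\bibitem{CTP}
J.-L. Colliot-Th\'el\`ene and B.~Poonen, \emph{Algebraic families of nonzero elements of Shafarevich-Tate groups}, J. Amer. Math. Soc. \textbf{13} (2000), 83--99.

\bibitem{Delaunay}
C.~Delaunay, \emph{Heuristics on Tate-Shafarevitch groups of elliptic curves defined over $\Q$}, Experiment. Math. \textbf{10} (2001), 191--196.

\bibitem{Faltings}
G.~Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. \textbf{1} (1988), 255--299.

\bibitem{Brauer3}
A.~Grothendieck, \emph{Le groupe de Brauer III}, Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, Amsterdam, 1968, pp.~88--188.

\bibitem{Kloosterman}
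R.~Kloosterman, \emph{The $p$-part of Tate-Shafarevich groups of elliptic curves can be arbitrarily large}, J. Th\'eor. Nombres Bordeaux \textbf{17} (2005), 787--800.

\bibitem{Kollar}
J.~Koll\'ar, \emph{Einstein metrics on five-dimensional Seifert bundles}, J. Geom. Anal. \textbf{15} (2005), 445--476.

\bibitem{Lipman}
J.~Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. (2) \textbf{107} (1978), 151--207.

\bibitem{Milne}
J.~S. Milne, \emph{Arithmetic duality theorems}, second ed., BookSurge, Charleston, SC, 2006.

\bibitem{PoonenFamily}
B.~Poonen, \emph{An explicit algebraic family of genus-one curves violating the Hasse principle}, J. Th\'eor. Nombres Bordeaux \textbf{13} (2001), 263--274.

\bibitem{PoonenBook}
B.~Poonen, \emph{Rational points on varieties}, Graduate Studies in Mathematics, vol.~186, American Mathematical Society, Providence, RI, 2017.

\bibitem{Schanuel}
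S.~H. Schanuel, \emph{Heights in number fields}, Bull. Soc. Math. France \textbf{107} (1979), 433--449.

\bibitem{Sen}
S.~Sen, \emph{Lie algebras of Galois groups arising from Hodge-Tate modules}, Ann. of Math. (2) \textbf{97} (1973), 160--170.

\bibitem{SW}
A.~Shnidman and A.~Weiss, \emph{Elements of prime order in Tate-Shafarevich groups of abelian varieties over $\Q$}, arXiv:2106.14096.

\bibitem{Smith}
A.~Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\bibitem{Tate}
J.~Tate, \emph{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'eminaire Bourbaki 1965/66, Expos\'e 306.

\end{thebibliography}

\end{document}
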